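\documentclass[reqno,11pt]{amsart}
\usepackage{amssymb}

\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\dd}{{\rm d}}
\newcommand{\e}[1]{{\rm e}^{#1}}
\newcommand{\ii}{{\rm i}}
\newcommand{\eps}{\varepsilon}
\newcommand{\Tr}{\operatorname{Tr}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\caE}{{\mathcal E}}
\newcommand{\caG}{{\mathcal G}}
\newcommand{\caM}{{\mathcal M}}
\newcommand{\caQ}{{\mathcal Q}}
\newcommand{\bbC}{{\mathbb C}}
\newcommand{\bbR}{{\mathbb R}}
\newcommand{\bbZ}{{\mathbb Z}}

\begin{document}

\title{Mott phases of the Bose-Hubbard model up to the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\maketitle

\begin{quote}
{\small
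We prove that the Bose-Hubbard model, with unrestricted occupation numbers, is a Mott insulator wherever its ground state is incompressible. In every dimension and for every hopping amplitude, density plateaus occur only at integer densities. Throughout each plateau the ground state is unique and gapped, the pressure is analytic at low temperature, and the density approaches its integer value at an exponential rate that we identify. For small hopping the critical lines are analytic and are given by the strong-coupling series.
}

\vspace{2mm}
\noindent
{\footnotesize\it 2020 Math.\ Subj.\ Class.: 82B10, 82B20, 82B26}
\end{quote}

\section{Introduction}

The Bose-Hubbard model describes bosons that hop on a lattice and repel each other when they share a site. Its ground state phase diagram was predicted in \cite{FWGF} to consist of Mott lobes, in which the density is pinned to an integer, surrounded by a superfluid. The boundaries of the lobes have been computed as formal series in the hopping amplitude $t$ \cite{FM}. The present paper establishes the Mott phase in the whole interior of every lobe, with no smallness assumption on $t$.

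The closest earlier work is by Fern\'andez, Fr\"ohlich and Ueltschi \cite{FFU}. They treated the lobe of density 1 in a simplified model with at most two bosons per site. Write $U$ for the repulsion, $\mu$ for the chemical potential and $d$ for the dimension. For $0<\mu<\frac U4$ and $t<\frac\mu{2d}-{\rm const}\,\frac{t^2}U$, they proved that the pressure is analytic at low temperature and that $|\rho-1|<\e{-a\beta}$ for some $a>0$. They excluded this phase for $t>\frac\mu{2d}+{\rm const}\,t(\frac tU)^{2/(d+2)}$. They left open the strip between the two domains, the model without a bound on occupation numbers, and the sign of the first correction to the critical line.

Other results on the lobes come from general perturbation theories. These apply well inside a lobe, at low temperature \cite{BKU,DFF} or in the ground state \cite{Yar,DFP}. Winding number estimates give Mott gaps at strong coupling for hard-core bosons in a staggered potential \cite{ALSSY} and for the fermionic Hubbard model \cite{Gro}. Entire lobes have been analyzed in mean-field theory \cite{BD,FLPP}. We know of no earlier result that reaches the boundary of a lobe of positive density for the Bose-Hubbard model on $\bbZ^d$.

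We now define the model. Let $d\geq1$, $t,U>0$, and $\Lambda=(\bbZ/L\bbZ)^d$ with $L\geq3$. The Hamiltonian acts on the full bosonic Fock space over $\Lambda$:
\begin{equation}
H=-t\sum_{\substack{x,y\in\Lambda\\|x-y|=1}}c_x^\dagger c_y+\tfrac12U\sum_{x\in\Lambda}n_x(n_x-1),\qquad n_x=c_x^\dagger c_x .
\end{equation}
With $N=\sum_xn_x$, the pressure and the density are
\begin{equation}
p(\beta,\mu)=\lim_{L\to\infty}\frac1{|\Lambda|}\log\Tr\e{-\beta(H-\mu N)},\qquad\rho(\beta,\mu)=\frac1\beta\frac{\partial p}{\partial\mu}.
\end{equation}
Let $E_L(N)$ be the lowest energy of $N$ particles, and let $e(\rho)$ be the limit of $E_L(N)/|\Lambda|$ as $L\to\infty$ and $N/|\Lambda|\to\rho$. It is standard that these limits exist and do not depend on the boundary conditions, and that $e$ is convex.

For real $n\geq0$, let $\mu_n^-\leq\mu_n^+$ be the left and right derivatives of $e$ at $n$, with $\mu_0^-=-\infty$. The zero-temperature density equals $n$ on the interval $(\mu_n^-,\mu_n^+)$, which may be empty. For integer $n$ these intervals sweep out the $n$-th lobe as $t$ varies. The case $n=0$, where $\mu_0^+=-2dt$, is settled in \cite{FFU}. We denote the distance to the critical lines by
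\begin{equation}
\Delta(\mu)=\min\{\mu_n^+-\mu,\;\mu-\mu_n^-\}.
\end{equation}

\begin{theorem}[Mott phases]\label{thmmain}\hfill

\noindent
Let $n>0$ be a real number with $\mu_n^-<\mu_n^+$. Then $n$ is an integer. For every compact interval $J\subset(\mu_n^-,\mu_n^+)$ there are $\beta_0,L_0,C,\kappa>0$ such that the following holds for $\mu\in J$, $\beta>\beta_0$ and $L\geq L_0$.
\begin{itemize}
\item[(a)] The function $p$ is real analytic in $(\beta,\mu)$.
\item[(b)] $|\rho(\beta,\mu)-n|\leq C\e{-\beta\Delta(\mu)}$. If $\mu\neq\frac12(\mu_n^-+\mu_n^+)$, then
$$\lim_{\beta\to\infty}\tfrac1\beta\log|\rho(\beta,\mu)-n|=-\Delta(\mu).$$
\item[(c)] The Gibbs state on $\Lambda$ satisfies $0\leq\langle c_x^\dagger c_y\rangle\leq C\e{-\kappa|x-y|}$.
\item[(d)] $H-\mu N$ has a unique ground state, which has $n|\Lambda|$ particles. The spectral gap tends to $\Delta(\mu)$ as $L\to\infty$, and
\begin{equation}\label{onebody}
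\mu_n^\pm=\pm\lim_{L\to\infty}\bigl[E_L(n|\Lambda|\pm1)-E_L(n|\Lambda|)\bigr].
\end{equation}
\end{itemize}
\end{theorem}

The proof occupies Sections \ref{secdimer}--\ref{seczeros}. The range of $\mu$ cannot be enlarged. Outside $[\mu_n^-,\mu_n^+]$ the density does not tend to $n$, by convexity. At the two endpoints it does not tend to $n$ exponentially fast, by (b) and monotonicity in $\mu$. Integrality of the density is a familiar consequence of having a unique gapped ground state \cite{Osh}. Here uniqueness is not assumed, so incompressible crystals of fractional density are excluded as well.

Equation \eqref{onebody} says that a single particle or hole determines the critical line. The series of \cite{FM} take this for granted, and we can now justify them.

\begin{theorem}[Critical lines]\label{thmlines}\hfill

\noindent
For each integer $n\geq1$ there is $t_0=t_0(d,n,U)>0$ such that $\mu_n^-<\mu_n^+$ for $0<t<t_0$. Both functions of $t$ extend holomorphically to $|t|<t_0$, and
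\begin{align*}
\mu_n^-&=(n-1)U+2dnt+d(n+1)\,[4dn-5n-1]\,\tfrac{t^2}U+O(t^3),\\
\mu_n^+&=nU-2d(n+1)t-dn\,[4d(n+1)-5n-4]\,\tfrac{t^2}U+O(t^3).
\end{align*}
\end{theorem}

We prove this in Section \ref{secsmall}. The coefficients are those of Freericks and Monien. Both square brackets are negative for $d=1$ and positive for $d\geq2$. Thus, for small $t$, quantum fluctuations widen every lobe in one dimension and narrow it in higher dimensions. This answers the question raised at the end of the introduction of \cite{FFU}.

Mott behavior stops exactly at the critical lines. Let $\caM$ be the union of the intervals $(\mu_n^-,\mu_n^+)$, $n=0,1,2,\dots$ For $h>0$, let $m_L(\mu,h)$ be the expectation of $c_0$ in the ground state of $H-\mu N-h\sum_x(c_x+c_x^\dagger)$.

\begin{theorem}[Absence of Mott phases outside the lobes]\label{thmout}\hfill

\noindent
Let $0<h\leq1$.
\begin{itemize}
\item[(a)] If $\mu\notin\caM$, then $\liminf_Lm_L(\mu,h)\geq a\,h^{d/(d+2)}$, where $a>0$ depends only on $d,t$.
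\item[(b)] If $\mu\in\caM$, then $\limsup_Lm_L(\mu,h)\leq Ch$, with $C$ independent of $h$.
\end{itemize}
\end{theorem}

The susceptibility is therefore infinite at every point outside the open lobes. The proof is in Section \ref{secdens}. We do not prove Bose-Einstein condensation there, nor that the lobes close at a finite $t$. Our theorems concern the Bose-Hubbard model itself and make no claim about the truncated model of \cite{FFU}.

The proofs represent the model as a limit of monomer-dimer systems, for which switching along alternating paths is a classical tool \cite{HL}. An inequality of Simon-Lieb type \cite{Sim,Lie} for dimers, and for the quantum XY model as a limit of dimers, was recently obtained in \cite{GCI}. We need a version that compares two \emph{different} Gibbs states, one of them in a field $h$. Incompressibility forces a linear response to this field, and the comparison turns linear response into exponential decay at $h=0$. Decay keeps the Lee-Yang zeros away from $h=0$. This allows us to carry analyticity in $(\beta,\mu)$ from large fields down to zero field.

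\section{Space-time dimer representation}
\label{secdimer}

We put $\hat c=\sum_xc_x$ and
$$
K=H-\mu N-h(\hat c+\hat c^\dagger),\qquad Z(h)=\Tr\e{-\beta K},\qquad P(\mu,h)=\frac{\log Z(h)}{\beta|\Lambda|}.
$$
For real $h$ the function $P$ is convex, and it is even in $h$. We write $\rho_{L,\beta}=\partial_\mu P$ and $m=\frac12\partial_hP=\langle c_0\rangle=\langle c_0^\dagger\rangle$. The $N$-particle space has dimension at most $2^{N+|\Lambda|}$, and
\begin{equation}\label{superstable}
H\geq\tfrac U{2|\Lambda|}N^2-(2dt+\tfrac U2)N,\qquad\pm(\hat c+\hat c^\dagger)\leq N+|\Lambda|.
\end{equation}
Hence $P\geq0$ and $\rho_{L,\beta}$ are bounded uniformly in $L$ and $\beta\geq1$, for bounded $\mu,h$. For the same reason $P(\mu,0)$ is within $C/\beta$ of its zero-temperature limit. So
\begin{equation}\label{Pinfty}
P(\mu,0)\longrightarrow P_\infty(\mu)=\sup_{\rho\geq0}\,[\mu\rho-e(\rho)]
\end{equation}
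locally uniformly in $\mu$, as $L,\beta\to\infty$ in any manner. Constants $C$ may change from line to line. They do not depend on $L$ or $\beta$ unless we say so.

For $0\leq\tau<\beta$ let $\langle A(\tau)B\rangle=Z^{-1}\Tr\e{-(\beta-\tau)K}A\,\e{-\tau K}B$, and extend this periodically in $\tau$. The Green function is
$$
G(z)=\langle c_x(\tau)c_0^\dagger\rangle,\qquad z=(x,\tau)\in\Lambda\times\bbR/\beta\bbZ .
$$
It is continuous in $\tau$ except at $0$, where it is right-continuous. For $h\geq0$,
\begin{equation}\label{Gbounded}
0\leq G(x,\tau)\leq G(0,\tau)\leq G(0,0)=1+\rho_{L,\beta},
\end{equation}
by positivity of the matrix elements of $\e{-\tau K}$, the Schwarz inequality, and convexity in $\tau$. We write $\int\dd z=\sum_x\int_0^\beta\dd\tau$ and $|z|=\max\{|x|_\infty,|\tau|\}$, with distances taken on the torus.

\begin{proposition}\label{propineq}\hfill
\begin{itemize}
\item[(a)] If $h=0$, then $\langle c_0^r(\tau)(c_0^\dagger)^r\rangle\leq r!\,G(0,\tau)^r$ for all $r\geq1$.
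\item[(b)] If $h>0$, then $G\geq m^2$ and $\int(G(z)-m^2)\,\dd z\leq m/h$.
\end{itemize}
\end{proposition}

Next we consider two systems with the same $t,U,\mu$. The first has size $L$, inverse temperature $\beta$, zero field, and Green function $G$. The second has parameters $L',\beta'$ and a field $h\geq0$, and we denote its correlations by $G',m'$. A \emph{box} is a set $S=X\times I$ of the following form.
\begin{itemize}
\item $X=\{-r,\dots,r\}^d$ with $2r+3\leq\min\{L,L'\}$. If $L=L'$ we also allow $X=\Lambda$.
\item $I=[-a,a]$ with $0<2a<\min\{\beta,\beta'\}$. If $\beta=\beta'$ we also allow the whole circle.
\end{itemize}
Integration over the boundary is defined by
\begin{equation}\label{boundary}
\int_{\partial S}F(z,z')=\sum_{x\in X}\sum_{\tau=\pm a}F\bigl((x,\tau),(x,\tau)\bigr)+t\sum_{(x,x')}\int_IF\bigl((x,\tau),(x',\tau)\bigr)\dd\tau .
\end{equation}
The last sum is over ordered pairs of neighbors with exactly one member in $X$. The first term is absent if $I$ is the whole circle.

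\begin{proposition}\label{propcomp}
If the time coordinate of $y$ is not an endpoint of $I$, then
$$
G(y)\leq 1_S(y)\,G'(y)+\int_{\partial S}G'(z)\,G(y-z')+hm'\int_SG(y-z)\,\dd z .
$$
\end{proposition}

To prove these propositions we split each site into $M$ copies, in the spirit of \cite{SG}. Let $\eps=1/(UM)$ and $\ell=\lfloor\beta/\eps\rfloor$. Let $W$ be the matrix on $\Lambda$ with entries $1+\eps\mu$ on the diagonal, $\eps t$ between neighbors, and $0$ otherwise. The entries are nonnegative for large $M$.

A \emph{cell} is a point $z\in\Lambda\times(\eps\bbZ/\ell\eps\bbZ)$. It carries white vertices $z_1^\circ,\dots,z_M^\circ$ and black vertices $z_1^\bullet,\dots,z_M^\bullet$. The bipartite graph $\caG$ has two kinds of edges:
\begin{itemize}
\item $z_j^\circ$ is joined to $z_j^\bullet$ with weight $M$;
\item $(x,\tau)_i^\bullet$ is joined to $(x',\tau+\eps)_j^\circ$ with weight $W_{xx'}$, for all $i,j$, whenever $W_{xx'}\neq0$.
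\end{itemize}
The weight of a matching is the product of its edge weights and of activities $\eta_v$ for the uncovered vertices, which are called monomers. Let $\Xi(A)$ be the total weight of the matchings of $\caG\setminus A$, and let $\Xi=\Xi(\emptyset)$.

When $\eta_v=\eps h$ for all $v$, we put $[A]_h=\Xi(A)/\Xi$. We write $A$ as a list, with $[A]_h=0$ if a vertex is repeated. An entry $z^\circ$ or $z^\bullet$ without an index means that the index is summed from $1$ to $M$. The two lemmas below contain what we need about this model.

\begin{lemma}\label{lemswitch}
Let $A,B$ be disjoint sets of vertices.
\begin{itemize}
\item[(a)] $[A]_0\leq\sum_\pi\prod_{\{u,v\}\in\pi}[uv]_0$, where $\pi$ runs over the partitions of $A$ into pairs of opposite colors.
\item[(b)] $[A\cup B]_0\leq[A]_0[B]_0+\sum_{u\in A,\,v\in B}[uv]_0\,[(A\cup B)\setminus\{u,v\}]_0$.
\item[(c)] {\rm(Heilmann and Lieb \cite{HL})} For $u\neq v$ and arbitrary complex activities,
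$$
\Xi\;\Xi(uv)-\Xi(u)\,\Xi(v)=\sum_{\omega}(-1)^{|\omega|+1}\,w(\omega)\,\Xi(\omega)^2 .
$$
The sum is over self-avoiding paths from $u$ to $v$. Here $|\omega|$ is the number of edges of $\omega$ and $w(\omega)$ is the product of their weights.
\end{itemize}
\end{lemma}

\begin{lemma}\label{lemlimit}
Fix $L,\beta,\mu$, and let $M\to\infty$.
\begin{itemize}
\item[(a)] With $\eta_v=\eps h$, we have $M^{-M\ell|\Lambda|}\,\Xi\to Z(h)$, locally uniformly in $h\in\bbC$.
\item[(b)] Associate $c_x^\dagger$ at time $\tau$ to $(x,\tau)^\circ$, and $c_x$ at time $\tau$ to $(x,\tau)^\bullet$, for $0\leq\tau<\ell\eps$. Let $h\geq0$, and let $A$ be a list of colored cells of fixed length. The difference between $[A]_h$ and the Gibbs expectation of the associated time-ordered product tends to zero, uniformly in the cells. At equal times, annihilation operators stand on the left.
\end{itemize}
\end{lemma}

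In particular $[z^\circ]_h$ and $[z^\bullet]_h$ tend to $m$, and $[0^\circ z^\bullet]_h-G(z)\to0$ uniformly in $z$.

\begin{proof}[Proof of Proposition \ref{propineq}]
For (a), sum Lemma \ref{lemswitch}(a) over $r$ white vertices of the cell $0$ and $r$ black vertices of the cell nearest to $(0,\tau)$. Then let $M\to\infty$.

For (b), fix a white vertex $u$. By Lemma \ref{lemswitch}(c), $[uv]_h-[u]_h[v]_h$ is nonnegative for black $v$ and nonpositive for white $v$. The latter is also true for $v=u$. The number of black monomers minus the number of white ones is $1$ for every matching of $\caG\setminus u$, and $0$ for every matching of $\caG$. Therefore
$$
[u]_h=\eps h\Bigl(\sum_{v\text{ black}}-\sum_{v\text{ white}}\Bigr)\bigl([uv]_h-[u]_h[v]_h\bigr)\geq\eps h\sum_{v\text{ black}}\bigl([uv]_h-[u]_h[v]_h\bigr).
$$
Sum over $u$ in the cell $0$ and let $M\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{propcomp}]
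Let $\caG,\caG'$ be the graphs of the two systems, with the same large $M$. We identify their cells in $S$, and also the edges that touch these cells. Fix a white vertex $u$ in the cell $0$, and a black vertex $v$ in the cell of $\caG$ nearest to $y$.

Let $D$ be a perfect matching of $\caG\setminus\{u,v\}$ and let $D'$ be any matching of $\caG'$. Walk from $u$, leaving white vertices along $D'$ and black vertices along $D$. No vertex is visited twice, because $D$ does not cover $u$. Stop as soon as one of the following happens:
\begin{itemize}
\item[(i)] the walk is at $v$;
\item[(ii)] it is at a white vertex $w$ that is a monomer of $D'$;
\item[(iii)] its next edge would leave $S$. We call this edge $pq$, with $p$ black and $q$ white.
\end{itemize}
Exchange the traversed edges between $D$ and $D'$. In case (iii), also delete $pq$ from the matching that the walk was about to follow. The result is a perfect matching of $\caG\setminus A$ and a matching of $\caG'\setminus A'$, where
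$$
(A,A')=(\emptyset,\{u,v\}),\qquad(\{w,v\},\{u\}),\qquad(\{q,v\},\{u,p\})
$$
in the three cases. The third formula holds whichever endpoint of $pq$ lies in $S$.

The old product of weights equals the new one times $1$, $\eps h$, and the weight $W_{pq}$ of the edge $pq$, respectively. Given the case, and given $w$ or $pq$, the operation is injective. Indeed the last vertex of the walk is then known, and we retrace the walk from $u$ with the roles of the matchings reversed. Consequently
$$
[uv]_0\leq1_S(v)\,[uv]'_h+\eps h\,[u]_h'\sum_{w\in S\text{ white}}[wv]_0+\sum_{pq}W_{pq}\,[up]'_h\,[qv]_0 ,
$$
where the last sum is over the edges with exactly one endpoint in $S$.

Sum over $u$ and $v$ in their cells and let $M\to\infty$. Edges within a cell never leave $S$. The edges of weight $1+\eps\mu$ leave it only at the times $\pm a$, and they give the first term of \eqref{boundary}. The edges of weight $\eps t$ give a Riemann sum for the second term, up to $O(\eps)$.
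\end{proof}

\begin{proof}[Proof of Lemma \ref{lemswitch}]
The symmetric difference of two matchings consists of disjoint alternating paths and cycles. To \emph{switch} a component is to exchange its edges between the two matchings. This preserves the product of the edge weights, and switching again undoes it.

(a) Take perfect matchings of $\caG\setminus A$ and of $\caG$, and fix $u\in A$. The path that starts at $u$ ends at some $v\in A$ of the other color. Switching it gives $[A]_0\leq\sum_v[uv]_0[A\setminus\{u,v\}]_0$. Now iterate.

(b) Take perfect matchings of $\caG\setminus(A\cup B)$ and of $\caG$. If no path joins $A$ to $B$, switch all the paths with endpoints in $B$. Otherwise switch one path from some $u\in A$ to some $v\in B$.

(c) Each product on the left is a sum over pairs of matchings. Switching the component of $u$ is a weight-preserving bijection between those pairs in the two sums for which this component does not reach $v$. In the remaining pairs it is a path $\omega$ from $u$ to $v$, of odd length in the first sum and of even length in the second. Off $\omega$ the two matchings are unconstrained.
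\end{proof}

\begin{proof}[Proof of Lemma \ref{lemlimit}]
Constants in this proof may depend on $L,\beta$. Let
$$
Q=\prod_xQ_x,\qquad Q_x=\prod_{0\leq j<n_x}\bigl(1-\tfrac jM\bigr)=\sum_{r=0}^M\binom MrM^{-r}(c_x^\dagger)^r|0\rangle\langle0|c_x^r ,
$$
where $|0\rangle$ is the vacuum at $x$. The commutation relations give
$$
M^M\e{\eta^\bullet c_x}Q_x\,\e{\eta^\circ c_x^\dagger}=\sum_{Y\subset\{1,\dots,M\}}M^{M-|Y|}(c_x^\dagger+\eta^\bullet)^{|Y|}|0\rangle\langle0|(c_x+\eta^\circ)^{|Y|}.
$$
We read this as a description of one cell. For $j\notin Y$ the edge $z_j^\circ z_j^\bullet$ is occupied. For $j\in Y$ each of $z_j^\circ,z_j^\bullet$ is a monomer or is matched to another time slice.

Let $\widehat W$ act as $W^{\otimes N}$ on $N$ particles. The vacuum expectation of $c_{y_1}\cdots c_{y_r}\widehat Wc_{x_1}^\dagger\cdots c_{x_s}^\dagger$ vanishes unless $r=s$. In that case it is the permanent of $(W_{x_iy_j})$, which is the sum over matchings between two slices. So if the activities depend only on the cell and the color,
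\begin{equation}\label{transfer}
M^{-M\ell|\Lambda|}\,\Xi=\Tr\prod_\tau\Bigl[\widehat W\,\e{\sum_x\eta^\bullet_{x,\tau}c_x}\,Q\,\e{\sum_x\eta^\circ_{x,\tau}c_x^\dagger}\Bigr],
\end{equation}
with later times on the left. The quantities $\Xi(A)$ in (b) are the derivatives of $\Xi$ with respect to these activities.

On each $N$-particle space, $\widehat WQ=1-\eps(H-\mu N)+O(\eps^2)$, and
$$
\|\widehat W\|\leq\e{\eps(|\mu|+2dt)N},\qquad0\leq Q\leq\e{-\frac12\eps U(N^2/|\Lambda|-N)}.
$$
The Lie product formula in each sector, with dominated convergence in $N$, proves (a) and (b) at $h=0$.

For general $h$, let $A$ have length $r\geq0$. The coefficient of $h^s$ in $\Xi(A)$, divided by the value of $\Xi$ at $h=0$, is $\frac{\eps^s}{s!}\sum_B[AB]_0$. Here $B$ runs over all lists of $s$ colored cells. This is a Riemann sum for the corresponding term of Duhamel's series in $h$. By Lemma \ref{lemswitch}(a) it is at most $C^{r+s}\lceil\frac{r+s}2\rceil!/s!$, uniformly in $M$ and $A$. We may therefore take the limit term by term.
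\end{proof}

\section{Decay of correlations}
\label{secdecay}

The following proposition contains Theorem \ref{thmmain}(c).

\begin{proposition}\label{propdecay}
Let $n>0$ be real and let $J\subset(\mu_n^-,\mu_n^+)$ be compact. There are $\beta_0,L_0,C,\kappa>0$ such that, at $h=0$,
$$
G(z)\leq C\e{-\kappa|z|}\qquad\text{for all }\mu\in J,\ \beta\geq\beta_0,\ L\geq L_0 .
$$
\end{proposition}

It rests on two lemmas. The first says that a weak response to one small field implies decay at zero field. The second bounds the response in terms of the compressibility.

\begin{lemma}\label{lemcrit}
There is $\alpha=\alpha(d,t)>0$ with the following property. Let $R\geq1$ be an integer and let $L,\beta>4R$. Suppose that for some $h>0$,
\begin{equation}\label{criterion}
m/h\leq\alpha R\qquad\text{and}\qquad hm\leq\alpha R^{-d-1}.
\end{equation}
Then the Green function at zero field satisfies $G(z)\leq2\,G(0)\,2^{-|z|/2R}$.
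\end{lemma}

\begin{lemma}\label{lemresponse}
Let $\mu$ and $b>0$ range over bounded sets. For $\beta\geq1$ and $0<h\leq1$,
$$
\frac mh\leq\frac C{b^2}+\frac\delta{2h^2},\qquad\text{where }\ \delta=\tfrac12\bigl[P(\mu+b,0)+P(\mu-b,0)\bigr]-P(\mu,0).
$$
\end{lemma}

\begin{proof}[Proof of Proposition \ref{propdecay}]
Let $b=\min_J\Delta$ and $\chi=1+C/b^2$, with $C$ from Lemma \ref{lemresponse}. Choose an integer $R\geq\chi/\alpha$, and then $h\in(0,1]$ with $h^2\chi\leq\alpha R^{-d-1}$. The function $P_\infty$ is affine on $[\mu_n^-,\mu_n^+]$. By \eqref{Pinfty}, $\delta\leq2h^2$ for all $\mu\in J$ once $L$ and $\beta$ are large. Then $m/h\leq\chi$, so \eqref{criterion} holds.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemcrit}]
We use Proposition \ref{propcomp} with $L'=L$, $\beta'=\beta$ and the given $h$. Let
$$
\varphi(S)=\int_{\partial S}G'(z)+hm|S| .
$$
Average this over the boxes with $r\in\{R,\dots,2R-1\}$ and $a\in[R,2R]$, writing $G'=(G'-m^2)+m^2$. A pair of neighbors crosses the boundary of at most one of these cubes. By Proposition \ref{propineq}(b), the average is at most
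$$
\frac{1+2dt}R\,\frac mh+(2+4dt)(4R)^dm^2+(4R)^{d+1}hm .
$$
The two conditions \eqref{criterion} imply $m^2\leq\alpha^2R^{-d}$. So for small $\alpha$, one of the boxes has $\varphi(S)\leq\frac12$.

Let $F(s)=\sup_{|y|>s}G(y)$. Proposition \ref{propcomp} gives $F(s)\leq\frac12F(s-2R)$ for $s\geq2R$. The times $\pm a$ are covered by right-continuity. We iterate this bound and use \eqref{Gbounded}.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lemresponse}]
We start from Bogoliubov's inequality; see \cite{TW} for a related link between order and the charge gap. The Duhamel inner product $(A,B)=\int_0^\beta\langle A^\dagger(\tau)B\rangle\dd\tau$ satisfies $(A,[K,B])=\langle[A^\dagger,B]\rangle$. For $A=N-\langle N\rangle$ and $B=[K,\hat c^\dagger]$ we find
$$
(A,B)=|\Lambda|m,\qquad(A,A)=|\Lambda|\,\partial_\mu^2P,\qquad(B,B)=|\Lambda|(2U\rho_{L,\beta}-\mu-2dt).
$$
By the Schwarz inequality,
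\begin{equation}\label{bogol}
m^2\leq C_1\,\partial_\mu^2P
\end{equation}
for bounded $\mu$ and $0<h\leq2$.

Let $\bar P(s)$ be the affine function that equals $P(\mu+s,0)$ at $s=\pm b$. For $|s|\leq b$ put $q(s)=P(\mu+s,h)-\bar P(s)$. Convexity in $h$ and in $\mu$ gives, at the point $(\mu+s,h)$,
$$
2hm\geq P(\mu+s,h)-P(\mu+s,0)\geq q(s).
$$
Hence $q''\geq q^2/(4C_1h^2)$ wherever $q>0$.

We now use the comparison argument of Keller and Osserman \cite{Kel,Oss}. The function
$$
\bar q(s)=24C_1h^2\bigl[(b+s)^{-2}+(b-s)^{-2}\bigr]
$$
satisfies $\bar q''\leq\bar q^2/(4C_1h^2)$ and diverges at $\pm b$. At a positive maximum of $q-\bar q$ we would have $(q-\bar q)''>0$, which is impossible. So $q(0)\leq\bar q(0)$, that is,
$$
P(\mu,h)-P(\mu,0)\leq\delta+48C_1h^2/b^2\qquad(0<h\leq2).
$$
Finally, $2hm\leq P(\mu,2h)-P(\mu,h)\leq P(\mu,2h)-P(\mu,0)$.
\end{proof}

\section{Density bounds}
\label{secdens}

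All Green functions in this section are at $h=0$. Let $\caE(N)=E_L(N)-\mu N$, with $\caE(N)=\infty$ for $N<0$. By the Perron-Frobenius theorem, the $N$-particle ground state $\Psi_N$ is unique, translation invariant, and strictly positive in the occupation basis. Thus
\begin{equation}\label{overlap}
\bigl(\Psi_{N+r},(c_0^\dagger)^r\Psi_N\bigr)>0 ,
\end{equation}
where from now on $(\cdot,\cdot)$ is the inner product of Fock space. We write $G_\beta$ for $G$, and $G_\infty$ for its limit as $\beta\to\infty$ at fixed $L$ and $(x,\tau)\in\Lambda\times\bbR$. By bounded convergence, Proposition \ref{propcomp} also holds when one of the two systems has $\beta=\infty$.

\begin{proposition}\label{propground}
Fix $L$ and $\mu$. Suppose that $G_\beta(z)\leq C\e{-\kappa|z|}$ for all large $\beta$. Then $\caE$ has a unique minimizer $N_L$. The numbers $\Delta_L^\pm=\caE(N_L\pm1)-\caE(N_L)$ are at least $\kappa$, and
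\begin{equation}\label{nobinding}
\caE(N_L\pm r)-\caE(N_L)\geq r\Delta_L^\pm\qquad(r\geq1).
\end{equation}
The spectral gap of $H-\mu N$ equals $\Delta_L=\min\{\Delta_L^+,\Delta_L^-\}$.
\end{proposition}

\begin{proof}
Suppose that $N$ and $N+r$ are both minimizers. Take $\tau=\beta/2$ in Proposition \ref{propineq}(a) and let $\beta\to\infty$. The right side tends to zero. The left side is a sum of nonnegative spectral terms, and by \eqref{overlap} one of them stays away from zero. So the minimizer is unique.

By \eqref{overlap} again, $G_\infty(0,\tau)$ has exponential decay rate exactly $\Delta_L^\pm$ as $\tau\to\pm\infty$. Hence $\Delta_L^\pm\geq\kappa$. Letting $\beta\to\infty$ and then $\tau\to\pm\infty$ in Proposition \ref{propineq}(a) gives \eqref{nobinding}.

It remains to treat the excited states with $N_L$ particles, and we may assume $N_L\geq1$. Let $O=c_{x_1}\cdots c_{x_r}c_{y_1}^\dagger\cdots c_{y_r}^\dagger$. Apply Lemma \ref{lemswitch}(b) to $O$ at time $0$ and $O^\dagger$ at time $\tau>0$. Let $M\to\infty$ and then $\beta\to\infty$. This bounds $\langle O^\dagger(\tau)O\rangle-|\langle O\rangle|^2$ by a finite sum of products of two ground state correlations. In each product, one factor has $N_L+1$ particles during the time interval $(0,\tau)$ and the other has $N_L-1$. Hence, at fixed $L$,
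$$
0\leq\langle O^\dagger(\tau)O\rangle-|\langle O\rangle|^2\leq C_{O,L}\,\e{-\tau(\Delta_L^++\Delta_L^-)}.
$$
The vectors $O\Psi_{N_L}$ span the $N_L$-particle space. So every excitation in that space costs at least $\Delta_L^++\Delta_L^-$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}, integrality and (d)]
Propositions \ref{propdecay} and \ref{propground} apply for $\mu\in J$ and $L\geq L_0$. Since the minimizer $N_L$ is unique for every $\mu\in J$, it is constant on $J$. Also $N_L/|\Lambda|\to n$, because $n$ is the only maximizer in \eqref{Pinfty}.

Let $L'\geq L\geq L_0$ and $\beta\geq\beta_0$. Apply Proposition \ref{propcomp} to these two tori, in both orders. We take $y=0$, $r=\lfloor(L-3)/2\rfloor$, and $I$ the whole circle. The boundary term is at most $CL^d\e{-\kappa L}$, so
\begin{equation}\label{finitesize}
|\rho_{L,\beta}-\rho_{L',\beta}|\leq C\e{-\kappa L/2}.
\end{equation}
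Letting $\beta\to\infty$, we get for large $L$
$$
\Bigl|\frac{N_L}{L^d}-\frac{N_{L+1}}{(L+1)^d}\Bigr|<\frac1{L^d(L+1)^d}.
$$
The two fractions are therefore equal. Their denominators are coprime, so their common value is an integer. Thus $n$ is an integer, and $N_L=n|\Lambda|$ for large $L$.

Let $\mu_L^\pm=\pm[E_L(n|\Lambda|\pm1)-E_L(n|\Lambda|)]$, so that $\Delta_L^\pm=\pm(\mu_L^\pm-\mu)$. For large $L$ we have $\mu_L^+>\max J$. Since $J$ is arbitrary, $\liminf\mu_L^+\geq\mu_n^+$. Taking $r=\lfloor\theta|\Lambda|\rfloor$ in \eqref{nobinding} gives
$$
\limsup_{L\to\infty}\mu_L^+\leq\frac{e(n+\theta)-e(n)}\theta\qquad(\theta>0).
$$
So $\mu_L^+\to\mu_n^+$. In the same way $\mu_L^-\to\mu_n^-$, and hence $\Delta_L\to\Delta(\mu)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}, (b)]
Part (a), which is proved independently in Section \ref{seczeros}, and convexity imply that $\rho_{L,\beta}\to\rho(\beta,\mu)$. Let $g_\beta(\tau)=\sum_xG_\beta(x,\tau)$ for $\beta\leq\infty$. These functions are uniformly bounded, by Proposition \ref{propdecay}. For $\tau>0$,
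$$
g_\infty(\tau)=|\Lambda|^{-1}\bigl(\hat c^\dagger\Psi_{N_L},\e{-\tau(K-\caE(N_L))}\,\hat c^\dagger\Psi_{N_L}\bigr),
$$
and $g_\infty(-\tau)$ is the same expression with $\hat c$ in place of $\hat c^\dagger$. Thus $g_\infty(\tau)\leq C\e{-\Delta_L|\tau|}$.

We compare the Gibbs state with the ground state. In Proposition \ref{propcomp} we take $S=\Lambda\times[-a,a]$ and let $a\uparrow\beta/2$. First take $G=G_\beta$, $G'=G_\infty$, $y=(x,\beta/2)$, and sum over $x$. This gives $g_\beta(\beta/2)\leq C\e{-\beta\Delta_L/2}$. Next take $y=0$, with the two systems in either order. This gives
\begin{equation}\label{upper}
|\rho_{L,\beta}-n|\leq\bigl[g_\infty(\tfrac\beta2)+g_\infty(-\tfrac\beta2)\bigr]\,g_\beta(\tfrac\beta2)\leq C\e{-\beta\Delta_L}.
\end{equation}
The upper bound follows as $L\to\infty$.

For the lower bound, take $G=G_\infty$, $G'=G_\beta$, and $y=(x,\tau)$ with $|\tau|>\beta/2$. Summing over $x$,
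$$
g_\infty(\tau)\leq g_\beta(\tfrac\beta2)\bigl[g_\infty(\tau-\tfrac\beta2)+g_\infty(\tau+\tfrac\beta2)\bigr].
$$
By \eqref{overlap}, $\e{\Delta_L^\pm|\tau|}g_\infty(\tau)$ has a positive limit as $\tau\to\pm\infty$. Therefore
\begin{equation}\label{glower}
g_\beta(\tfrac\beta2)\geq\tfrac12\e{-\beta\Delta_L/2}.
\end{equation}

Let $\pi_N$ be the probability of finding $N$ particles in the Gibbs state. The norm of $\hat c^\dagger$ on the $N$-particle space is $\sqrt{|\Lambda|(N+1)}$. The Schwarz inequality for traces gives
$$
g_\beta(\tfrac\beta2)\leq\sum_N(N+1)\sqrt{\pi_N\pi_{N+1}}\leq C|\Lambda|^2\sqrt{\Var N}+C\e{-\beta|\Lambda|}.
$$
Here we used $\pi_N\pi_{N+1}\leq\Var N$, and the bound $\pi_N\leq\e{-2\beta N}$ for $N\geq C|\Lambda|$, which follows from \eqref{superstable}. Together with \eqref{glower} we obtain, for large $L$,
\begin{equation}\label{compress}
\partial_\mu\rho_{L,\beta}=\beta\Var N/|\Lambda|\geq C^{-1}|\Lambda|^{-5}\e{-\beta\Delta_L}.
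\end{equation}

Suppose that $\mu$ is closer to $\mu_n^+$ than to $\mu_n^-$; the other case is symmetric. Fix $\theta>0$ with $\Delta(\mu-\theta)=\Delta(\mu)+\theta$, and enlarge $J$ to contain $\mu-\theta$. Take $L=\lceil\beta^2\rceil$. Use \eqref{upper} at $\mu-\theta$, and integrate \eqref{compress} over $[\mu-1/\beta,\mu]$. As $\beta\to\infty$,
$$
\rho_{L,\beta}(\mu)-n\geq\e{-\beta(\Delta(\mu)+o(1))}-\e{-\beta(\Delta(\mu)+\theta-o(1))}.
$$
By \eqref{finitesize}, $\rho_{L,\beta}(\mu)$ differs from $\rho(\beta,\mu)$ by at most $C\e{-\kappa\beta^2/2}$. The claim follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmout}]
Part (b) follows from Lemma \ref{lemresponse} and \eqref{Pinfty}, since $\delta\to0$ if $b$ is small and fixed.

For (a), let $a=2^{-d-1}\alpha$ and $R=\lceil h^{-2/(d+2)}\rceil$. Suppose that $m_L(\mu,h)<ah^{d/(d+2)}$ for infinitely many $L$. For each such $L>4R$, the conditions \eqref{criterion} hold for all large $\beta$. Lemma \ref{lemcrit} and Proposition \ref{propground} then give
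$$
\caE(N)-\caE(N_L)\geq\kappa|N-N_L|,\qquad\kappa=\tfrac{\log2}{2R}.
$$
Thus $\max_N[\mu'N-E_L(N)]$ is affine in $\mu'\in[\mu-\kappa,\mu+\kappa]$, and so is $P_\infty$. If its slope is $n$, then $\mu\in(\mu_n^-,\mu_n^+)$. By Theorem \ref{thmmain}, $n$ is an integer, so $\mu\in\caM$.
\end{proof}

\section{Lee-Yang zeros}
\label{seczeros}

We use the theorem of Heilmann and Lieb \cite{HL}. It states that for a finite graph with nonnegative edge weights and a common monomer activity $\eta$, the partition function vanishes only for purely imaginary $\eta$. The next proposition locates a gap in these zeros. For the Ising model, the passage from mixing to analyticity was made by other means in \cite{Ott}.

\begin{proposition}\label{propzeros}
Let $Y=\int\sqrt{G(z)}\,\dd z$, with $G$ taken at zero field. Every zero of $Z(h)$ is purely imaginary and has modulus at least $1/Y$.
\end{proposition}

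\begin{proof}
Let $F(s)$ be the value of $\Xi$ at $\eta_v=\ii s_v$, with $s_v$ real. The number of monomers is even, so $F$ is a real polynomial. It is affine in each variable. At these activities $\Xi(\omega)$ is real when $|\omega|$ is odd and imaginary when $|\omega|$ is even. Lemma \ref{lemswitch}(c) therefore shows that, wherever $F\neq0$,
$$
\Gamma_{uv}:=-\partial_u\partial_v\log|F|=\frac{\partial_uF\,\partial_vF-F\,\partial_u\partial_vF}{F^2}\geq0 .
$$
This holds also for $u=v$, where $\Gamma_{uu}=(\partial_uF/F)^2$.

The following discriminant argument is familiar from the theory of stable polynomials \cite{WW}. Adding $\lambda$ to $s_w$ multiplies $F$ by $1+\lambda f_w$, where $f_w=\partial_wF/F$. Hence it changes $\Gamma_{uv}$ into
$$
\Gamma_{uv}+\vartheta\,\partial_w\Gamma_{uv}+\vartheta^2\,\Gamma_{uw}\Gamma_{wv},\qquad\vartheta=\frac\lambda{1+\lambda f_w}.
$$
This is nonnegative for a dense set of real $\vartheta$. With $\gamma_{uv}=\sqrt{\Gamma_{uv}}$, it follows that
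\begin{equation}\label{discriminant}
|\partial_w\Gamma_{uv}|\leq2\gamma_{uv}\gamma_{uw}\gamma_{wv}
\end{equation}
for all $u,v,w$, distinct or not.

Put $s_v=\eps\sigma$ for all $v$, and let $\sigma_1$ be the smallest positive zero of $F$ on this line. For $0\leq\sigma<\sigma_1$ let $y(\sigma)=\eps\max_u\sum_v\gamma_{uv}$. Use \eqref{discriminant} to bound the derivative of $\sqrt{\Gamma_{uv}+\delta}$, integrate, and let $\delta\downarrow0$. We get $\gamma_{uv}(\sigma)\leq\gamma_{uv}(0)+\eps\int_0^\sigma\sum_w\gamma_{uw}\gamma_{wv}$, and so
$$
y(\sigma)\leq y(0)+\int_0^\sigma y(\sigma')^2\,\dd\sigma'.
$$
If $\sigma_1<1/y(0)$, then $y$ is bounded on $[0,\sigma_1)$. So is $|\frac{\dd}{\dd\sigma}\log F|\leq\eps\sum_v\gamma_{vv}$, and $F$ cannot vanish at $\sigma_1$. Thus $\sigma_1\geq1/y(0)$.

At $\sigma=0$ we have $\Gamma_{uv}=[uv]_0$, which vanishes for equal colors. The Schwarz inequality and the symmetry among the indices of a cell give
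$$
\sum_j[0_i^\circ z_j^\bullet]_0^{1/2}\leq\Bigl(M\sum_j[0_i^\circ z_j^\bullet]_0\Bigr)^{1/2}=[0^\circ z^\bullet]_0^{1/2},
$$
and likewise with the colors exchanged. So $y(0)\leq\eps\sum_z[0^\circ z^\bullet]_0^{1/2}$, which tends to $Y$. The proposition now follows from the Heilmann-Lieb theorem, evenness in $h$, Lemma \ref{lemlimit}(a), and Hurwitz's theorem.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmmain}, (a)]
We follow Bernstein's argument for separately analytic functions; see \cite{Sic}. Separate analyticity was combined with the Lee-Yang theorem at nonzero field in \cite{FR}.

Apply Proposition \ref{propdecay} to a slightly larger interval than $J$, with $\beta_0\geq1$. Fix $\beta_1>\beta_0$ and $\mu_1\in J$, and let $\caQ\subset\bbR^2$ be a small closed square centered at $(\beta_1,\mu_1)$. Then $Y\leq C_2$ on $\caQ$, uniformly in $L\geq L_0$. For $(\beta,\mu)\in\caQ$, Proposition \ref{propzeros} shows that $f_L=|\Lambda|^{-1}\log Z$ is holomorphic in $h$ on the simply connected domain
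$$
\Omega=\bbC\setminus\{\ii\sigma:\sigma\in\bbR,\ |\sigma|\geq1/C_2\}.
$$
The Taylor coefficients of $Z$ are nonnegative, so $\Re f_L(h)\leq f_L(|h|)$. Also $f_L(0)$ is bounded. By the Borel-Carath\'eodory inequality, $f_L$ is bounded on compact subsets of $\Omega$, uniformly in $L$ and in $(\beta,\mu)\in\caQ$.

Expand $f_L$ in products of Chebyshev polynomials of $\beta$ and $\mu$ adapted to $\caQ$. The coefficients $a_{jk}(h)$ are integrals of $f_L$ over $\caQ$ against measures of total variation at most $4$. So they are holomorphic on $\Omega$ and locally bounded there, uniformly in $j,k,L$.

By Proposition \ref{proplarge} of the appendix, $f_L$ is holomorphic and uniformly bounded in a complex neighborhood of $(\beta_1,\mu_1,h_1)$, for some $h_1>0$. The two branches of the logarithm agree, since both are real at real points. If $\caQ$ is small enough, Cauchy's estimate on Bernstein ellipses gives $|a_{jk}(h)|\leq C2^{-j-k}$ on a fixed disc around $h_1$. The two-constants theorem then gives
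$$
|a_{jk}(0)|\leq C\,2^{-\theta(j+k)},
$$
where $\theta>0$ is a harmonic measure that does not depend on $j,k,L$.

The Chebyshev series at $h=0$ thus converges in a fixed complex neighborhood of $\caQ$, and its sum is bounded uniformly in $L$. On $\caQ$ the sum is $f_L$, which tends to $p$. By Vitali's theorem, $p$ is analytic at $(\beta_1,\mu_1)$.
\end{proof}

\section{Small-hopping expansions}
\label{secsmall}

In view of \eqref{onebody}, we only have to control one particle or one hole, uniformly in the volume. We use the exponential ansatz of Kirkwood and Thomas \cite{KT}, in the fixed-point form of \cite{DK,Yar2}. Constants here depend on $d,n,U$.

\begin{proof}[Proof of Theorem \ref{thmlines}]
Take $\mu=(n-\frac12)U$. Up to a constant, $H-\mu N=V+t\sum_eT_e$. Here $V=\sum_xV_x$ with $V_x=\frac U2(n_x-n)^2$, and $T_e=-c_x^\dagger c_y-c_y^\dagger c_x$ for a bond $e=\{x,y\}$. Let $V_e=V_x+V_y$. We use the $\ell^1$ norm $\|\cdot\|$ in the basis of configurations $|\xi\rangle$. Then $\|T_e\psi\|\leq C\|(1+V_e)\psi\|$.

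Let $\Phi$ be the configuration with $n$ bosons at every site. Put $X(\xi)=\{x:\xi_x\neq n\}$ and $\theta_\xi=\bigotimes_{x\in X(\xi)}|\xi_x\rangle\langle n|$. These operators commute with each other and have norm at most $1$. They satisfy $\theta_\xi\Phi=|\xi\rangle$ and $[V_x,\theta_\xi]=V_x(\xi)\theta_\xi$.

Consider the translation invariant vectors $v=\sum v_\xi|\xi\rangle$ with $n|\Lambda|$ particles that are orthogonal to $\Phi$. We give them the norm
$$
\|v\|_*=\|Vv\|/|\Lambda|=\sum_\xi V_x(\xi)|v_\xi| .
$$
Let $\hat v=\sum v_\xi\theta_\xi$, and let $\hat v_e$ be the part of this sum where $X(\xi)$ meets $e$. Both $\hat v_e$ and $[V_e,\hat v_e]$ have norm at most $C\|v\|_*$. So for $\|v\|_*\leq1$, the operator $\tilde T_e=\e{-\hat v}T_e\e{\hat v}=\e{-\hat v_e}T_e\e{\hat v_e}$ obeys
\begin{equation}\label{Ttilde}
\|\tilde T_e\psi\|\leq C\|(1+V_e)\psi\|.
\end{equation}

Since $\e{-\hat v}V\e{\hat v}=V+[V,\hat v]$, the vector $\e{\hat v}\Phi$ is an eigenvector of $V+t\sum T_e$ provided that
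$$
v=-tV^{-1}\Pi\sum_e\tilde T_e\Phi .
$$
Here $\Pi$ removes the component along $\Phi$. The right side is holomorphic in $v$, and by \eqref{Ttilde} its $\|\cdot\|_*$ norm is at most $C|t|$ on the unit ball. By Cauchy's estimate it is a contraction of the ball of radius $\frac12$ for complex $|t|<t_0$, with $t_0$ independent of $L$. The fixed point $v$ and the eigenvalue $E$ are holomorphic in $t$.

Let $\tilde K=\e{-\hat v}(V+t\sum T_e)\e{\hat v}-E$. Then $\tilde K\Phi=0$, so
$$
\tilde K|\xi\rangle=[\tilde K,\theta_\xi]\Phi=V(\xi)|\xi\rangle+t\sum_{e:\,e\cap X(\xi)\neq\emptyset}[\tilde T_e,\theta_\xi]\Phi .
$$
Each term in the sum has norm at most $CV_e(\xi)$. After decreasing $t_0$ we get $\|(\tilde K-V)\psi\|\leq\frac14\|V\psi\|$.

Restrict $\tilde K$ and $V$ to the translation invariant vectors with $n|\Lambda|+q$ particles. By the Neumann series for the resolvent, every eigenvalue of $\tilde K$ lies in a disc $|z-\nu|\leq\nu/4$ around an eigenvalue $\nu$ of $V$. Moreover $\nu\geq U|q|/2$. For $0<t<t_0$ the ground state of each sector is translation invariant. The case $q=0$ shows that $E$ is the lowest eigenvalue in that sector, and then
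$$
\caE(n|\Lambda|+q)-\caE(n|\Lambda|)\geq\tfrac38U|q| .
$$
Hence $\mu_n^-<\mu<\mu_n^+$, and Theorem \ref{thmmain} applies.

For $q=\pm1$, the eigenvalue $\nu=U/2$ is simple and the others are at least $3U/2$. So $\tilde K$ has exactly one eigenvalue $z_L^\pm(t)$ in the first disc, and it is holomorphic for $|t|<t_0$. For $0<t<t_0$ we have $\mu_L^\pm=\mu\pm z_L^\pm(t)$, which tends to $\mu_n^\pm$ by \eqref{onebody}. Vitali's theorem gives the holomorphic extension and the convergence of the Taylor coefficients.

These coefficients are given by nondegenerate perturbation theory on a large torus, as in \cite{FM}. Consider an extra particle at $x$. Its hopping contributes $-2d(n+1)t$ to $z_L^+$. There are three contributions of second order, in units of $t^2/U$.
\begin{itemize}
\item The $4d$ oriented bonds at $x$ are no longer available for ordinary virtual particle-hole pairs. This gives $4dn(n+1)$.
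\item A virtual pair has its hole next to $x$, and the extra particle fills this hole. This gives $-2d(2d-1)n(n+1)$.
\item A boson hops onto $x$ and back, with intermediate energy $2U$. This gives $-dn(n+2)$.
\end{itemize}
For a hole the first order term is $-2dnt$, the first two contributions are unchanged, and the third is $-d(n^2-1)$. Adding up gives the stated formulas.
\end{proof}

\appendix
\section{Cluster expansion at large field}

A strong field creates a large gap at each site, and the hopping becomes a small perturbation. We bound the polymer weights with the Schwarz lemma, as in \cite{Yar}.

\begin{proposition}\label{proplarge}
Let $\beta_1>0$ and $\mu_1\in\bbR$. There are $h_1>0$ and a complex polydisc centered at $(\beta_1,\mu_1,h_1)$ on which $|\Lambda|^{-1}\log Z$ is holomorphic and bounded uniformly in $L$.
\end{proposition}

\begin{proof}
Let $\lambda$ be large and let $\omega=U\lambda^2-\mu_1-\frac U2$. On one site, consider
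\begin{multline*}
\tfrac U2(c^\dagger c-\lambda^2)^2+\omega(c-\lambda)^\dagger(c-\lambda)\\=\tfrac U2c^\dagger c(c^\dagger c-1)-\mu_1c^\dagger c-\omega\lambda(c+c^\dagger)+{\rm const}.
\end{multline*}
Its $j$-th eigenvalue is at least $j\omega$, for $j=0,1,\dots$ The coherent state with parameter $\lambda$ shows that the lowest one is at most $U\lambda^2/2\leq2\omega/3$. Subtract the lowest eigenvalue and call the result $k$. Then $k$ has a unique ground state $\phi$, its $j$-th eigenvalue is at least $j\omega/3$, and $(c-\lambda)^\dagger(c-\lambda)\leq1+k/\omega$.

The real number $s=(\phi,c\phi)$ thus satisfies $|s-\lambda|\leq1$. The operator $b=c-s$ satisfies
$$
(\phi,b\phi)=0,\qquad b^\dagger b\leq4+2k/\omega .
$$
Let $h_1=\omega\lambda-2dts$, which is positive for large $\lambda$. Up to a constant proportional to $|\Lambda|$,
$$
K=\sum_x\tilde k_x-t\sum_{e=(x,y)}b_x^\dagger b_y,\qquad\tilde k=k-(\mu-\mu_1)c^\dagger c-(h-h_1)(c+c^\dagger),
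$$
where $e$ runs over the oriented bonds.

Let $\psi$ be a unit vector and let $u=(\psi,(k_x+k_y)\psi)$. Write $\psi=\psi_0+\psi_1$, where $\psi_0$ is the component with both sites in the state $\phi$. Then $(b_x\psi_0,b_y\psi_0)=0$. In the Hilbert space norm, $\|b_x\psi_0\|\leq2$, $\|\psi_1\|^2\leq3u/\omega$ and $\|b_x\psi_1\|^2\leq14u/\omega$, and the same holds for $b_y$. Hence
\begin{equation}\label{formbound}
|(\psi,b_x^\dagger b_y\psi)|\leq C\omega^{-1/2}(1+u).
\end{equation}

Fix a large number $\bar t$. For a set $X$ of sites, give each oriented bond in $X$ a complex coupling with $|t_e|\leq\bar t$, and let
$$
A_X=\beta\Bigl(\sum_{x\in X}\tilde k_x-\sum_{e=(x,y)}t_eb_x^\dagger b_y\Bigr).
$$
Choose $\lambda$ large and then the polydisc small. By \eqref{formbound}, we can arrange the following for all $X$:
\begin{itemize}
\item $A_X$ is a holomorphic family of sectorial forms, and $\Re A_X\geq\sum_{x\in X}(\frac12\beta_1k_x-1)$;
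\item $\Tr\e{-\beta_1k/2}\leq2$, and $\zeta=\Tr\e{-\beta\tilde k}$ has real part at least $\frac12$.
\end{itemize}
The trace norm of $\e{-A_X}$ is at most $\Tr\e{-\Re A_X}$. For matrices this follows from the Lie product formula and H\"older's inequality, and it extends to $A_X$ by finite-dimensional approximation. So $\zeta^{-|X|}\Tr\e{-A_X}$ is holomorphic and bounded by $(4{\rm e})^{|X|}$.

For a set $F$ of oriented bonds, let $X(F)$ be its set of sites. Let $z(F)$ be the normalized trace above for $X=X(F)$, with $t_e=0$ for $e\notin F$. Define
$$
w(F)=\sum_{F'\subset F}(-1)^{|F\setminus F'|}z(F').
$$
The weight $w(F)$ factorizes over the connected components of $F$. When all $t_e=t$, we have $Z=\e{{\rm const}\,\beta|\Lambda|}\zeta^{|\Lambda|}\sum_Fw(F)$.

As a function of $(t_e)_{e\in F}$, the weight $w(F)$ is bounded by $(32{\rm e}^2)^{|F|}$, and it vanishes whenever some $t_e$ vanishes. The Schwarz lemma, applied in each variable, gives at $t_e=t$
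$$
|w(F)|\leq(32{\rm e}^2\,t/\bar t\,)^{|F|}.
$$
The number of connected sets of $j$ bonds through a site is at most $C_d^j$. So for $\bar t$ large, depending only on $d$ and $t$,
$$
\sum_{F\text{ connected}:\ X(F)\ni x}|w(F)|\,\e{|X(F)|}\leq1\qquad\text{for every site }x .
$$
Under this condition the theorem of Koteck\'y and Preiss \cite{KP} states that $\log\sum_Fw(F)$ is given by an absolutely convergent cluster series, of modulus at most $|\Lambda|$. The terms of the series are holomorphic on the polydisc, which proves the proposition.
\end{proof}

\end{document}
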